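\documentclass[10pt,letterpaper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\Sel}{\mathrm{Sel}_{\rm BK}}
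\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Frob}

\begin{document}

\title[The Bloch--Kato conjecture in arbitrary infinity type]{The Bloch--Kato conjecture in rank zero for conjugate self-dual motives of arbitrary infinity type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-zero central $L$-value forces the Bloch--Kato Selmer group to vanish for regular conjugate-symplectic cuspidal representations of $\GL_n$, of any rank $n\geq 2$ and any infinity type, over CM fields that are not imaginary quadratic. The hypotheses are a condition on the Lie algebra of the Galois image and, for even $n$, descent to a definite unitary group. Nothing is assumed locally at $p$ or about the residual representation. Over a CM field of degree divisible by four, the result applies at every prime to all conjugate-symplectic twists of all symmetric powers of a non-CM modular elliptic curve over the real subfield. The main new tool is an explicit level raising class, built from a higher Chow cycle on the supersingular locus of a Kudla--Rapoport divisor.
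\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F\neq\Q$ be a totally real field and let $K/F$ be a CM extension, with quadratic character $\eta$. Let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A_K)$, $n\geq 2$, such that $\Pi^\cc\simeq\Pi^\vee$. We suppose that at each archimedean place the parameter of $\Pi$ is a sum of characters $(z/\bar z)^{a_i}$ with distinct exponents $a_i\in\frac12+\Z$. These exponents, which form the \emph{infinity type} of $\Pi$, are otherwise arbitrary. Let $p$ be any prime, fix $\overline{\Q}_p\simeq\mathbf{C}$, and let $V=V_\Pi$ be the associated representation of $G_K$, normalised so that
\[
V^\cc\simeq V^\vee(1),\qquad L(V,s)=L(\Pi,s+\tfrac12).
\]
The Bloch--Kato conjecture \cite{BK} predicts that $\Sel(K,V)=0$ when $L(\Pi,\frac12)\neq 0$.

For an elliptic newform twisted by an anticyclotomic character of a biquadratic field, Do \cite{Do} studies this prediction in the different regions into which the infinity types fall, by means of diagonal cycles with two CM factors. The number of such regions grows with $n$ and with $[F:\Q]$. Our aim is to treat all of them at once.

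Let $\mathfrak g$ be the Lie algebra of the $p$-adic Lie group $\Gal(K(V,\mu_{p^\infty})/F)$. We consider three hypotheses:
\begin{itemize}
\item[(irr)] $V$ is absolutely irreducible as a $\mathfrak g$-module;
\item[(prox)] some element of $[\mathfrak g,\mathfrak g]$ is fixed by a complex conjugation $\cc\in G_F$ and has integer eigenvalues on $V$, the largest of which is simple;
\item[(def)] if $n$ is even, $\Pi$ is a base change from a totally definite unitary group.
\end{itemize}
Hypothesis (def) is automatic if $4\mid n[F:\Q]$, and also if $\Pi$ is square-integrable at a finite place that is not split over $F$. In particular it is no condition when $[F:\Q]$ is even.

Our first result is a reciprocity law. Let $\phi$ and $\phi'$ be eigenforms, of any weights, on totally definite unitary groups $U(2r)\subset U(2r+1)$, and let $\sP(\phi,\phi')$ be their Gan--Gross--Prasad period. To a suitable inert prime $\lambda$, of residue characteristic $\ell$, one attaches Shimura varieties $\iota:X\to X'$ of dimensions $2r-1$ and $2r$. The supersingular locus of $X'$ turns $\phi'$ into a cohomology class $\tau$ of degree $2r$. Write $\{\alpha_i^{\pm1}\}$ and $\{1,\beta_i^{\pm1}\}$ for the Satake parameters of $\phi$ and $\phi'$ at $\lambda$, and $\doteq$ for equality up to a sign and a power of $\ell$.

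\begin{introthm}[Theorem~\ref{thm:rec}]\label{A}
Suppose that $\alpha_r\equiv\ell\pmod{p^m}$. Then there is a Frobenius-invariant class $\xi\in H^{2r-1}(X_{K_\lambda^{\rm ur}},\sL/p^m(r))$, where $\sL$ is the local system given by the weight of $\phi$, which has the same Hecke eigenvalues as $\phi$ and satisfies
\[
\int\iota^*\tau\cup\xi\doteq(\ell-1)(\ell+1)^3\prod_{i<r}(\alpha_i+\alpha_i^{-1}-\ell-\ell^{-1})\prod_{i\leq r}(\beta_i+\beta_i^{-1}-2)\cdot\sP(\phi,\phi')\pmod{p^m}.
\]
\end{introthm}

The class $\xi$ is written down from rational functions on Deligne--Lusztig varieties. No Galois representation, Ihara lemma or $R=\mathbf T$ theorem is used, so $\phi$ may be endoscopic and $p$ is unrestricted. This leads to our main result.

\begin{introthm}[Theorem~\ref{thm:BK}]\label{B}
Assume {\rm (irr)}, {\rm (prox)} and {\rm (def)}. Then
\[
L(\Pi,\tfrac12)\neq0\quad\Longrightarrow\quad\Sel(K,V_\Pi)=0.
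\]
\end{introthm}

The hypotheses are easy to check for symmetric powers.

\begin{introthm}[Theorem~\ref{thm:sym}]\label{C}
Let $f$ be a non-CM Hilbert newform over $F$ of even weights and trivial central character. Suppose that $f$ has no non-trivial inner twist, or that its Hecke field has completion $\Q_p$ at the chosen prime. Let $n\geq2$. If $n\equiv2\pmod 4$ and $[F:\Q]$ is odd, suppose also that $f$ is a twist of Steinberg at some prime that does not split in $K$. Let $\chi$ be a Hecke character of $K$, of any conductor and infinity type, with $\chi|_{\A_F^\times}=\eta^n$, and put $\Pi=(\Sym^{n-1}f)_K\otimes\chi$. Then
\[
L(\Pi,\tfrac12)\neq0\quad\Longrightarrow\quad\Sel(K,V_\Pi)=0.
\]
\end{introthm}

If $f$ comes from an elliptic curve, every $p$ is allowed. For $n=2$ and $K$ biquadratic we obtain, for the forms in Theorem~\ref{C}, the conclusion of \cite[Thm.~B]{Do} without ordinarity, without the splitting of $p$, without conditions on the level or the class number, and without assuming that $\chi$ factors through the imaginary quadratic subfields.

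\begin{rmk*}
We do not treat $F=\Q$, where the Shimura varieties are not compact, nor analytic rank one. Like \cite{LTXZZ} and \cite{Peng}, we use the endoscopic classification for unitary groups \cite{Mok,KMSW,CZ}, and so inherit its reliance on the twisted weighted fundamental lemma. We do not assume their hypothesis on the Galois action on the cohomology of unitary Shimura varieties. In its place we use the congruence relation of \cite{DHKZ}.
\end{rmk*}

\subsection{Relation to previous works}

For $n=2$ and characters of finite order, the level raising method is due to Bertolini--Darmon \cite{BD}; Nekov\'a\v{r} \cite{Ne1} gave a version with bounded error terms. Over imaginary quadratic fields in which $p$ splits, characters of infinite order are treated by Castella--Hsieh \cite{CH}, Castella--Do \cite{CD} and Burungale--Sangiovanni Vincentelli \cite{BSV}, and certain motives of rank four by Alonso--Castella--Rivero \cite{ACR}. Do \cite{Do} treats biquadratic fields.

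In higher rank, the basic result is that of Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ} for $\GL_n\times\GL_{n+1}$; see also \cite{CZa}. The closest work to ours is that of Peng \cite{Peng}. He proves the implication in Theorem~\ref{B} for even $n$ and the minimal infinity type $(\frac{n-1}2,\dots,\frac{1-n}2)$, at primes satisfying a list of admissibility conditions. As far as we know, Theorem~\ref{B} is the first result valid for all $n\geq 2$ and all infinity types.

Several ideas are borrowed. The passage from $L(\Pi,\frac12)$ to a period, through a seesaw and a Burger--Sarnak argument \cite{BS}, is Peng's. The shape of Theorem~\ref{A} is that of the first reciprocity law of \cite{LTXZZ}, whose Appendix~B contains identities close to Lemma~\ref{lem:building}. The class $\tau$ comes from Xiao--Zhu \cite{XZ}. Higher Chow groups of supersingular loci were used for level raising, at primes of good reduction, by Zhou \cite{Zhou} and Tao \cite{Tao}. Lemma~\ref{lem:t} is a uniform version of a theorem of Boyer \cite{Boyer}. The first step of Proposition~\ref{prop:isotypic} adapts an argument of Nekov\'a\v{r} \cite{Ne2}, and the twisting in Proposition~\ref{prop:psi} is in the spirit of Mazur--Rubin \cite{MR}. What is new is the class $\xi$, and with it the treatment of general weights, of odd $n$, and of all $p$.

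\section{Preliminaries}

Throughout, $E$ is a sufficiently large finite extension of $\Q_p$, with ring of integers $\cO$ and uniformiser $\varpi$, and $\cO_m=\cO/p^m$. The cyclotomic character is $\epsilon$, and $\Fr$ denotes geometric Frobenius.

\subsection{Galois representations associated to automorphic representations}\label{ss:aut}

Let $\Sigma$ be a conjugate self-dual cuspidal representation of $\GL_k(\A_K)$ whose exponents are distinct at each archimedean place, and lie either all in $\frac12+\Z$ or all in $\Z$. By \cite{ChH,Car}, $\Sigma$ is tempered, and there is a semisimple representation $V_\Sigma$ of $G_K$ that corresponds at every finite place to $\Sigma\otimes|\cdot|^{1/2}$ in the first case and to $\Sigma$ in the second. It is pure at every finite place, of weight $-1$ or $0$ respectively. It is de Rham at $p$, with Hodge--Tate weights given by the exponents. We extend the notation additively to isobaric sums.

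We need the following parts of the endoscopic classification \cite{Mok,KMSW,CZ}. A discrete automorphic representation $\pi$ of a unitary group has an isobaric base change. If the group is anisotropic, the base change is compatible with $\pi$ at all split places. We say that $\pi$ is \emph{of tempered type} if its base change is a sum of distinct conjugate self-dual cuspidal representations. A member $\otimes\pi_v$ of the packet of such a parameter is automorphic exactly when the product of the characters attached to the $\pi_v$ is trivial on the global component group, and it then has multiplicity one. If $\pi$ is cohomological and of tempered type, we write $V_\pi$ for the Galois representation of its base change.

\subsection{Unitary Shimura varieties}\label{ss:sh}

Fix an embedding $\tau_0:K\to\mathbf C$ and a CM type containing it. Fix a polarised abelian variety $\cA_0$ with complex multiplication by $\cO_K$ of that type, defined over a finite Galois extension $K'/\Q$ that contains $K$.

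Let $X$ be the Shimura variety, at a neat level, of the unitary group of a hermitian space of signature $(k-1,1)$ at $\tau_0$ and $(k,0)$ at the other archimedean places. It is smooth of dimension $k-1$ over $K$, and it is projective because $F\neq\Q$. Write $\bar X=X_{\bar K}$. Over $K'$, it classifies polarised abelian varieties $\cA$ with an $\cO_K$-action and a level structure on the space of $\cO_K$-linear maps between the Tate modules of $\cA_0$ and $\cA$ \cite[\S\S3--4]{RSZ}. A stable lattice $L$ in an algebraic representation gives an $\cO$-local system $\sL$ of weight zero; put $\sL_m=\sL/p^m$. By Weyl's construction, $\sL[1/p]$ and the morphisms between such local systems are cut out, over $K'$ and up to Tate twist, by algebraic correspondences on fibre powers of $\cA\times\cA_0$.

Let $\ell_0\neq p$ be a prime that splits completely in $K'$ and at which the level is hyperspecial, and let $w_0\mid\ell_0$ be a prime of $K$. Let $t$ be the Hecke operator at $w_0$, with coefficients in $\Z[1/\ell_0]$, whose Satake transform is
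\[
\prod_{i\neq j}(1-\ell_0x_i/x_j).
\]
It is its own transpose. Its eigenvalue on a cohomological $\pi$ is non-zero exactly when $\pi$ is of tempered type.

\begin{lem}\label{lem:t}
The operator $t$ kills $H^i(\bar X,\sL_m)$ for all $m$ and all $i\neq k-1$. Hence it kills $H^i(\bar X,\sL)$ for $i\neq k-1$, and the torsion of $H^{k-1}(\bar X,\sL)$.
\end{lem}

\begin{proof}
By duality we may take $i<k-1$. Let $Y$ be the geometric special fibre of the smooth projective moduli scheme at a place above $w_0$. One factor $\cG$ of $\cA[\ell_0^\infty]$ has dimension one and height $k$, another is its dual, and the rest are \'etale or multiplicative. The ordinary locus $Y^{\rm ord}$ is affine, because the Hasse invariant is a section of an ample line bundle. So $H^i(Y,\sL_m)$ injects into $H^i(Y-Y^{\rm ord},\sL_m)$.

The Hecke algebra at $w_0$ is generated by the finite flat correspondences that classify subgroups of $\cG[\ell_0]$ (see \cite{HT}) and the inverse of the central one. Through their trace maps they act compatibly on the cohomology of $Y$ and of $Y-Y^{\rm ord}$. Thus $t$ acts by a cohomological correspondence on a scheme of quasi-isogenies that is finite over $Y$. Such a correspondence is a map of sheaves, and its stalk at $y$ is given by a formal linear combination of quasi-isogenies out of $\cG_y$.

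To find this combination, lift $y$ to characteristic zero and apply $t$ to the Tate module of $\cG$. A one-dimensional formal group over $\overline{\F}_{\ell_0}$ has one subgroup of each order. Hence the reduction of a lattice depends only on its image in the \'etale quotient and on the volume of its intersection with the connected part. If the connected part has height $h$, the resulting action of the Hecke algebra factors through the specialisation $(x_1,\dots,x_h)=(x,\ell_0x,\dots,\ell_0^{h-1}x)$ of the Satake transform. Off $Y^{\rm ord}$ we have $h\geq2$, so $t$ acts there by zero.
\end{proof}

Put $r=\lfloor k/2\rfloor$. By Matsushima's formula, $H^{k-1}(\bar X,\sL(r))\otimes\overline{\Q}_p$ is a sum over $\pi_f$ of the level-invariants of $\pi_f$ tensored with a Galois module $H(\pi_f)$. For $\pi$ of tempered type, each of the $k$ members of the discrete series packet at $\tau_0$ contributes at most one dimension. Therefore
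\begin{equation}\label{eq:dim}
\dim H(\pi_f)\leq k,\qquad\text{and}\qquad\dim H(\pi_f)\leq k-1\ \text{ if the base change of $\pi$ is $\mathbf 1\boxplus\Pi'$.}
\end{equation}
Indeed, on the generator of the component group attached to $\mathbf 1$, the character of one member of the packet differs from those of all the others.

\begin{thm}[Congruence relation, {\cite[\S5]{DHKZ}}]\label{thm:ES}
For almost all primes $w$ of $K$ of degree one, the action of $\Fr_w$ on $H^{k-1}(\bar X,\sL(r))[1/p]$ is killed by the Hecke polynomial at $w$. This is a monic polynomial over the $\cO$-valued spherical Hecke algebra, which specialises at any $\pi$ of tempered type to the characteristic polynomial of $\Fr_w$ on $V_\pi$.
\end{thm}

We use this only on the image of $t$. There it also follows from the relation with constant torsion coefficients, by raising the level at $p$ and applying Lemma~\ref{lem:t} to the Hochschild--Serre spectral sequence. With the opposite sign convention for canonical models one must read $V_\pi^\cc$ for $V_\pi$. Our hypotheses and conclusions are invariant under $\cc$, so the choice does not matter.

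\section{The construction}\label{s:con}

In this section we work with the following data.
\begin{enumerate}
\item $\WW$ is a totally positive definite hermitian space of dimension $N=2r$, and $\WW'=\WW\perp Ke$ with $(e,e)=1$. Their unitary groups are $G\subset G'$. We put $d=2r-1$.
\item $U'\subset G'(\A_{F,f})$ is a compact open subgroup whose component at $p$ is neat, and $U=U'\cap G(\A_{F,f})$. The finite set $S$ of rational primes contains $2$, $p$, the primes ramified in $K'$, and those at which $\cA_0$ or its polarisation has bad reduction. Outside $S$, the group $U'$ is the stabiliser of a self-dual lattice containing $e$.
\item $L$ and $L'$ are stable lattices in algebraic representations of $G$ and $G'$ over $E$, with a $G$-invariant pairing $L\times L'\to\cO$.
\item $\phi$ and $\phi'$ are algebraic modular forms of levels $U$ and $U'$, with values in $L$ and $L'$, each lying in an irreducible automorphic representation. Their period is
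\[
\sP(\phi,\phi')=\sum_{g\in G(F)\backslash G(\A_{F,f})/U}\langle\phi(g),\phi'(g)\rangle.
\]
\item $\ell\notin S$ is a prime whose Frobenius in $\Gal(K'/\Q)$ is a complex conjugation, and $\lambda\mid\ell$ is a prime of $F$. Thus $F_\lambda=\Q_\ell$, the prime $\lambda$ is inert in $K$, and it splits completely in $K'/K$.
\item The base changes of $\phi$ and $\phi'$ have Satake parameters $\{\alpha_1^{\pm1},\dots,\alpha_r^{\pm1}\}\subset\cO^\times$ and $\{1,\beta_1^{\pm1},\dots,\beta_r^{\pm1}\}$ at $\lambda$, and $\alpha_r\equiv\ell\pmod{p^m}$.
\end{enumerate}

We multiply the hermitian form by a totally positive element of $F$ that has valuation one at $\lambda$ and is a unit at the other primes above $\ell$. This does not change the groups. A \emph{vertex lattice of type $j$} is a lattice $\Lambda$ with $\Lambda\subset\Lambda^\vee\subset\ell^{-1}\Lambda$ and $\dim_{\F_{\ell^2}}\Lambda^\vee/\Lambda=j$. The letters $A$, $B$, $C$ will denote vertex lattices in $\WW_\lambda$ of types $2r$, $2r-2$, $0$ respectively. The group $U_\lambda$ is now the stabiliser of a lattice of type $2r$. Suppressing the variable in $G(\A_{F,f}^\lambda)$, we regard $\phi$ as a function $\phi(A)$. Likewise $\phi'$ is a function on the vertex lattices of type $2r+1$ in $\WW'_\lambda$.

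\subsection{Identities on the building}

For fixed $C$, the lattices $A\subset C$ correspond to the Lagrangians of $C/\ell C$. Put $\delta(A,A')=\dim A/(A\cap A')$, and for a function $f$ on these lattices put
\[
(\mathsf Hf)(A)=\sum_{A'\subset C}(-\ell)^{-\delta(A,A')}f(A').
\]
For $A\subset B\subset C$, define
\[
\phi_1(\cdot,C)=\mathsf H\phi,\qquad\phi_2(A,B)=\sum_{C\supset B}\phi_1(A,C),\qquad\phi_3(A,C)=\sum_{A\subset B\subset C}\phi_2(A,B).
\]

\begin{lem}\label{lem:building}
The following hold.
\begin{enumerate}
\item[(i)] $\sum_{A\subset B}\phi_2(A,B)=0$, and hence $\sum_{A\subset C}\phi_3(A,C)=0$.
\item[(ii)] $\sum_{C\supset A}\phi_1(A,C)\equiv0\pmod{p^m}$.
\item[(iii)] $\mathsf H\phi_3(\cdot,C)=u\cdot\mathsf H\phi$ for a constant $u\in\cO$ such that
\[
u\doteq(\ell+1)\prod_{i<r}(\alpha_i+\alpha_i^{-1}-\ell-\ell^{-1})\pmod{p^m}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Call $f$ \emph{harmonic} if $\sum_{A\subset B}f(A)=0$ for all $B\subset C$. Given $A'$, one of the $\ell+1$ lattices $A\subset B$ is closest to $A'$, and the other $\ell$ are one step further away. So $\mathsf Hf$ is harmonic, which gives (i).

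We prove exact forms of (ii) and (iii). They are linear relations among translates of a spherical vector, so it suffices to prove them for the spherical vector of a principal series. Fix a maximal isotropic flag in $\WW_\lambda$. For a lattice $\Lambda$ and $1\le i\le r$, let $\ell^{-v_i(\Lambda)}\cO_{K,\lambda}$ be the lattice it induces on the $i$th graded piece, in a fixed basis. Put $n_i=\ell^{2(r-i)+1}$ and $x_i=n_i\alpha_i$. We may then take $\phi=\chi$, where $\chi(\Lambda)=\prod x_i^{v_i(\Lambda)}$.

For $A\subset C$ let $I=I(A,C)=\{i:v_i(C)=v_i(A)+1\}$. We use the sizes of Bruhat cells: in a hermitian space of dimension $2s$ over $\F_{\ell^2}$ with a maximal isotropic flag, the number of Lagrangians whose jumps among $1,\dots,s$ form a given set $J$ is $\prod_{i\notin J}\ell^{2(s-i)+1}$. So for given $A$ and $I$ there are $\prod_{i\notin I}n_i$ lattices $C$, and for given $C$ and $I$ there are $\prod_{i\in I}n_i$ lattices $A$.

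Let $A_0\subset C$ be the lattice with $I=\emptyset$; then $|I(A,C)|=\delta(A,A_0)$. Viewed on full flags, harmonic functions are eigenfunctions of the finite Hecke algebra for one fixed character. Hence a harmonic function that is invariant under the Borel subgroup is determined by its value at $A_0$. It follows that
\[
\phi_1(A,C)=b\,\chi(C)(-\ell)^{-|I|},\qquad b=\prod_i\Bigl(1-\frac1{\ell\alpha_i}\Bigr).
\]
Summing over $C\supset A$ gives $b\,\chi(A)\prod_in_i(1-\alpha_i/\ell)$, which proves (ii).

A lattice $B\supset A$ is an isotropic line in $\ell^{-1}A/A$. Let $j\in\{1,\dots,2r\}$ be its position relative to the full flag, and put $k=\min(j,2r+1-j)$. Counting Lagrangians in $B^\vee/B$ gives
\begin{equation}\label{eq:phi2}
\phi_2(A,B)=b\,\chi(A)\,y_j\prod_{i<k}\frac{n_i}{\ell^2}(1-\ell\alpha_i)\prod_{i>k}n_i\Bigl(1-\frac{\alpha_i}\ell\Bigr),
\end{equation}
where $y_j=-x_j/\ell$ for $j\leq r$ and $y_j=1$ for $j>r$. Since $\mathsf H\phi_3(\cdot,C)$ is harmonic and Borel-invariant, it equals $u\,\phi_1(\cdot,C)$ with
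\[
u=\frac1{b\,\chi(C)}\sum_{A\subset B\subset C}(-\ell)^{-|I(A,C)|}\phi_2(A,B).
\]
By \eqref{eq:phi2}, $u$ is a Laurent polynomial in the $\alpha_i$ with coefficients in $\Z[1/\ell]$. It remains to evaluate it at $\alpha_r=\ell$. There \eqref{eq:phi2} vanishes unless $k=r$. For given $A\subset C$, the number of $B$ between them with $k=r$ is $\ell^{2|I-\{r\}|}$. The sum over $I$ now factors, and gives
\[
u|_{\alpha_r=\ell}=(1+\ell^{-1})\prod_{i<r}\frac{n_i}{\ell^2}(1-\ell\alpha_i)(1-\ell/\alpha_i).\qedhere
\]
\end{proof}

\subsection{A special divisor and its supersingular locus}\label{ss:geom}

Let $\mathsf W$ be the hermitian space that has signature $(N-1,1)$ at $\tau_0$, is non-split at $\lambda$, and is isomorphic to $\WW$ at all other places. Put $\mathsf W'=\mathsf W\perp Ke$, and choose a self-dual lattice in $\mathsf W'_\lambda$ containing $e$. Let $X'$ be the Shimura variety of $\mathsf W'$ whose level is $U'$ away from $\lambda$ and the stabiliser of this lattice at $\lambda$. Let $\iota:X\to X'$ be the Shimura variety of $\mathsf W$ at the induced level.

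The moduli problem of \S\ref{ss:sh} gives a smooth projective model $\cX'$ of $X'$ over $\cO_{K,\lambda}$. Adding an element of $\Hom_{\cO_K}(\cA_0,\cA)\otimes\Z_{(\ell)}$ that corresponds to $e$ under the level structure gives a model $\cX$ of $X$, finite over $\cX'$. It is a union of components of a Kudla--Rapoport divisor \cite{KR2}. Let $Y$ and $Y'$ be the geometric special fibres.

At a prime $v\neq\lambda$ not above $S$, the same moduli problems give smooth projective models of both $X$ and $X'$ over the strict henselisation. (If $v\nmid\ell$, use the original hermitian form.) The reason is that $(e,e)$ is a unit at $v$, so that the extra homomorphism splits $\cA_0[v^\infty]$ off $\cA[v^\infty]$, while the components at the other primes of $F$ are rigid.

Let $\mathcal N$ be the unitary Rapoport--Zink space of signature $(1,N)$, with special divisors $\cZ(y)$ for $y\in\WW'_\lambda$. We recall four facts.
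\begin{enumerate}
\item[(a)] (\cite{VW,KR1}) A vertex lattice $\Lambda\subset\WW'_\lambda$ of type $2s+1$ gives a smooth projective connected variety $\cV(\Lambda)\subset\mathcal N$ of dimension $s$. It is isomorphic to the variety of totally isotropic $s$-planes for the form $\sum x_iy_i^\ell$ in $2s+1$ variables. Vertex lattices $\Lambda_1\supset\Lambda$ correspond to $\F_{\ell^2}$-rational isotropic subspaces, and $\cV(\Lambda_1)$ consists of the planes containing that subspace. We have $\cV(\Lambda)\cap\cV(\Lambda')=\cV(\Lambda+\Lambda')$, understood to be empty unless the sum is a vertex lattice. Also $\cV(\Lambda)\subset\cZ(y)$ if and only if $y\in\Lambda$.
\end{enumerate}
For a vertex lattice $\Lambda\subset\WW_\lambda$, write $\cV_\Lambda=\cV(\Lambda\oplus\cO_{K,\lambda}e)$. Thus $\cV_A$, $\cV_B$, $\cV_C$ have dimensions $r$, $r-1$, $0$.
\begin{enumerate}
\item[(b)] (\cite{KR2}, \cite[\S13]{LZ}) The completions of $\cX'$ and $\cX$ along their geometric supersingular loci are
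\[
G'(F)\backslash\bigl(\mathcal N\times G'(\A_{F,f}^\lambda)/U'^\lambda\bigr)\qquad\text{and}\qquad G(F)\backslash\bigl(\cZ(e)\times G(\A_{F,f}^\lambda)/U^\lambda\bigr),
\]
compatibly with $\iota$ and with the Hecke operators away from $\ell$.
\item[(c)] (\cite{LRZ}) $\cZ(e)$ is regular, and it is formally smooth away from the points $\cV_C$.
\item[(d)] (\cite{XZ}, \cite[\S4 and App.~B.4]{LTXZZ}) The intersection numbers, in the special fibre of $\mathcal N$, of the $\cV(\Lambda)$ of dimension $r$ define a spherical Hecke operator. Its eigenvalue on $\phi'$ is $\doteq\prod_{i\leq r}(\beta_i+\beta_i^{-1}-2)$.
\end{enumerate}

The stratum containing a supersingular point is determined by the hermitian module $\Hom_{\cO_K}(\cA_0,\cA)\otimes\Z_{(\ell)}$, with its level structure and, on $\cX$, its marked element. These data are unchanged by conjugation over $\F_{\ell^2}$. Hence $\Fr_\lambda$ preserves every stratum, at every level prime to $\ell$. In particular it preserves the trivialisations of $\sL$ and $\sL'$ along the strata that come from (b).

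The strata of dimension $r$ in $Y'$, weighted by $\phi'$, therefore define a Frobenius-invariant Hecke eigenclass
\[
\tau\in H^{2r}(Y',\sL'(r))=H^{2r}(\bar X',\sL'(r)).
\]
We also regard $\tau$ as a class on $\cX'$ over the strict henselisation of $\cO_{K,\lambda}$.

Let $Z\supset Z_1\supset Z_0$ be the unions in $Y$ of the images of the $\cV_A$, the $\cV_B$ and the $\cV_C$. The components of $Z$ are indexed by $G(F)\backslash G(\A_{F,f})/U$. Let $[\phi]=\sum\phi(A)[\cV_A]$, a cycle on $Z$ with coefficients in $\sL$. Since $\cV_A$ is itself one of the strata of dimension $r$ in $Y'$, (d) gives
\begin{equation}\label{eq:period}
\langle\iota^*\tau,[\phi]\rangle\doteq\prod_{i\leq r}(\beta_i+\beta_i^{-1}-2)\cdot\sP(\phi,\phi').
\end{equation}

\begin{lem}\label{lem:div}
Fix $A$. For $C\supset A$, let $D_C$ be the divisor $\sum_{A\subset B\subset C}\cV_B$ on $\cV_A$. Then $(\ell+1)(D_C-D_{C'})$ is principal for all $C,C'\supset A$.
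\end{lem}

\begin{proof}
In the description (a), $C$ is a rational isotropic $r$-plane $\bar C$. The determinant of the pairing of the tautological plane $M$ with $\bar C$ is a section $s_C$ of $\det M^{-1}$. At a geometric point, the left kernel of this pairing is $M\cap\bar C^\perp$. This equals $M_0=M\cap\bar C$, because $\bar C^\perp/\bar C$ has no isotropic line. The right kernel has the same dimension, and it contains both $M_0$ and a Frobenius translate of $M_0$. So $M_0$ is rational, and $s_C$ vanishes exactly on $D_C$.

By symmetry, ${\rm div}(s_C)=\mu D_C$ with $\mu$ independent of $C$. Restrict to the Fermat curve of planes that contain a rational isotropic $(r-1)$-plane meeting $\bar C$ trivially. There $s_C$ is the equation of a line, so it has degree $\ell+1$. Hence $\mu\mid\ell+1$.
\end{proof}

\subsection{The singular points}

Let $x\in Z_0$ be the point given by $\cV_C$, and let $\cX_x$ be the strict henselisation of $\cX$ at $x$. Let $\tilde\cX$ be its blow-up at $x$, with exceptional divisor $\mathbf P\simeq\mathbf P^{N-1}$, and let $\tilde Y$ be the strict transform of the special fibre. The following description is close to that in \cite{LRZ}.

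\begin{lem}\label{lem:cone}
We have ${\rm div}(\ell)=\tilde Y+(\ell+1)\mathbf P$, and $Q=\tilde Y\cap\mathbf P$ is the Fermat hypersurface of degree $\ell+1$. The projectivised tangent spaces $P_A$ of the $\cV_A$, for $A\subset C$, are the $\F_{\ell^2}$-rational linear subspaces of $Q$ of dimension $r-1$.
\end{lem}

\begin{proof}
Grothendieck--Messing theory identifies the cotangent space at $x$ of the special fibre of $\mathcal N$ with $C\otimes\overline{\F}_\ell$, in such a way that $y\in C$ is the linear term of an equation of $\cZ(y)$. So the tangent space has a hermitian $\F_{\ell^2}$-structure, and by (a) the tangent space of $\cV_A$ is the annihilator of $A/\ell C$.

Let $f$ be an equation of $\cZ(e)$, and let $f_0$ be the leading form of $f$ modulo $\ell$. It vanishes on all rational isotropic lines, since each is tangent to some $\cV_A$. A rational non-isotropic line is tangent to $\cZ(y_2)\cap\dots\cap\cZ(y_N)$ for some orthonormal vectors $y_i\in C$. This intersection is the Rapoport--Zink space of signature $(1,1)$. On it $f$ cuts out the quasi-canonical divisor of level one \cite[Prop.~8.1]{KR1}, which is defined by an Eisenstein polynomial of degree $\ell+1$. Hence $\deg f_0\leq\ell+1$. If the inequality were strict, $f_0$ would vanish at all rational points, which is impossible in degree at most $\ell^2$.

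Subtract from $f_0$ a multiple of the hermitian form, so that the difference vanishes at one non-isotropic rational point. On a non-degenerate rational projective line through that point it has $\ell+2$ zeros, so it vanishes there. Any two non-isotropic rational points are joined by a chain of such lines. Thus the difference vanishes at all rational points, and is zero. So on $\cZ(e)$, the function $\ell$ has the hermitian form as its leading term, up to a unit. The lemma follows.
\end{proof}

The cohomology of $Q$ is torsion-free and lies in even degrees. Rationally, its middle cohomology is spanned by the $[P_A]$ \cite[\S3]{Tate}. Let $h$ be the hyperplane class. For a class $b$ of middle degree put $b^0=(\ell+1)b-\deg(b)h^{r-1}$, a class of degree zero. The usual formula for linear subspaces of a hypersurface gives $[P_A]\cdot[P_{A'}]=(1-(-\ell)^{r-\delta(A,A')})/(\ell+1)$, that is, $[P_A]^0\cdot[P_{A'}]=-(-\ell)^{r-\delta(A,A')}$. Hence for an $L$-valued function $f$,
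\begin{equation}\label{eq:H}
\mathsf Hf=0\quad\Longrightarrow\quad\sum_{A\subset C}f(A)[P_A]^0=0.
\end{equation}

Let $i$ and $j$ be the inclusions of the special and generic fibres of $\cX$ over the strict henselisation of $\cO_{K,\lambda}$. Put $\sK=i^*Rj_*\sL_m(r)$, so that $H^*(Y,\sK)=H^*(X_{K_\lambda^{\rm ur}},\sL_m(r))$. Write $\{f\}$ for the Kummer class of a function $f$. On the smooth locus, $(a,b)\mapsto a+\{\ell\}\cup b$ is a Frobenius-equivariant isomorphism
\begin{equation}\label{eq:split}
\sL_m(r)\oplus\sL_m(r-1)[-1]\xrightarrow{\ \sim\ }\sK,
\end{equation}
and we use it to write classes as pairs. Let $Y^*=\tilde Y-Q$ be the punctured strict henselisation of $Y$ at $x$. By proper base change, a class on $Q$ extends uniquely to $\tilde Y$, and so defines a class on $Y^*$.

\begin{lem}\label{lem:local}
There is a universal sign $\varepsilon$ such that the following hold.
\begin{enumerate}
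\item[(i)] Let $b\in H^{d-1}(Q,\sL_m(r-1))$, and let $a\in H^d(Y^*,\sL_m(r))$ have residue $\varepsilon(\ell+1)b^0$ along $Q$. Then the class $(a,(\ell+1)b)\in H^d(Y^*,\sK)$ comes from the stalk $H^d(\sK_x)$.
\item[(ii)] $\Fr_\lambda$ acts on $H^d_x(Y,\sK)$ by the scalar $\ell^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We omit the coefficients. We have $H^d(\sK_x)=H^d(\cX_x[1/\ell])$.

(i) The Gysin image of $b^0$ in $H^{2r}(\tilde\cX)=H^{2r}(\mathbf P)$ is its degree, which is zero. So $b^0$ is the residue along $\tilde Y$ of a class $y\in H^d(\tilde\cX-\tilde Y)$. The image of $y$ in $H^d(Y^*,\sK)$ is $(a',b^0)$, where $a'$ is the residue of $\{\ell\}\cup y$ along $Y^*$. The residues along $\tilde Y$ and along $\mathbf P$ anticommute, and $\ell$ has order $\ell+1$ along $\mathbf P$. So up to a universal sign $\varepsilon$, the residue of $a'$ along $Q$ is $\ell+1$ times that of $y|_{\mathbf P-Q}$. By transversality, the latter is $b^0$. Since $H^d(\tilde Y)=H^d(Q)=0$, we get $a'=a$. Finally, $h^{r-1}$ vanishes on $Y^*$ if $r>1$, and if $r=1$ the pair $(0,1)$ is the image of $\{\ell\}$.

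(ii) By absolute purity, $\cX_x-\{x\}$ has no cohomology in degrees $1,\dots,4r-2$. So the residue map $H^d(\sK_x)\to H^{d-1}(Y^*)$ is injective, and $H^d_x(Y,\sK)$ is a quotient of
\[
H^{d-1}(Y^*,\sK)=H^{2r-2}(Y^*,\sL_m(r))\oplus H^{2r-3}(Y^*,\sL_m(r-1)).
\]
Consider the Gysin sequence of $Q\subset\tilde Y$. The second summand vanishes, because $h:H^{2r-4}(Q)\to H^{2r-2}(Q)$ is injective. The first is a quotient of $H^{2r-2}(Q,\sL_m(r))$. Frobenius fixes the classes $[P_A]$, so it acts on this group by $\ell^{-2}$.
\end{proof}

\subsection{The level raising class and the reciprocity law}

Let $I_\lambda$ be the inertia group. Write $\int$ for the trace map $H^{2d+1}(X_{K^{\rm ur}_\lambda},\cO_m(d+1))\to H^1(I_\lambda,\cO_m(1))=\cO_m$.

\begin{thm}\label{thm:rec}
There is a class $\xi\in H^d(X_{K_\lambda^{\rm ur}},\sL_m(r))$ that is fixed by $\Fr_\lambda$, has the same eigenvalues as $\phi$ for the Hecke operators away from $S\cup\{\ell\}$, and satisfies
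\[
\int\iota^*\tau\cup\xi\doteq(\ell-1)(\ell+1)^3\prod_{i<r}(\alpha_i+\alpha_i^{-1}-\ell-\ell^{-1})\prod_{i\leq r}(\beta_i+\beta_i^{-1}-2)\cdot\sP(\phi,\phi')\quad\text{in }\cO_m.
\]
\end{thm}

\begin{proof}
\emph{Step 1: a higher Chow cycle.} The scheme $Z-Z_1$ is a disjoint union of the varieties $\cV_A-\bigcup_B\cV_B$. On each of them choose $C_0\supset A$, and use Lemma~\ref{lem:div} to choose functions $f_C$ with divisors $(\ell+1)(D_C-D_{C_0})$. Put
\[
g_A=\sum_{C\supset A}\{f_C\}\otimes\phi_1(A,C).
\]
Constants have trivial Kummer class over $\overline{\F}_\ell$. With Lemma~\ref{lem:building}(ii), this shows that $g_A$ is independent of all choices, and that its residue along $\cV_B$ is $(\ell+1)\phi_2(A,B)$. The $g_A$ thus form a Frobenius-invariant Hecke eigenclass in $H^1(Z-Z_1,\sL_m(1))$, which is the Borel--Moore homology of $Z-Z_1$ in degree $d$.

Since $\dim Z_1=r-1$, we have an exact sequence of Borel--Moore homology groups
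\[
0\to H_d(Z)\to H_d(Z-Z_1)\to H_{d-1}(Z_1),
\]
whose last map sums the residues along each component of $Z_1$. By Lemma~\ref{lem:building}(i), our class extends uniquely to $Z$. As $Y$ is smooth of dimension $d$ near $Z-Z_0$, restriction gives a Frobenius-invariant Hecke eigenclass
\[
g\in H^d_{Z-Z_0}(Y-Z_0,\sL_m(r)).
\]

\emph{Step 2: extension across the singular points.} Let $x$ be given by $\cV_C$. The divisors $\cV_B$ through $x$ are smooth. So on the blow-up of $\cV_A$ at $x$, the residue of $g_A$ along $P_A$ is $(\ell+1)\phi_3(A,C)$. By Lemma~\ref{lem:building}(i),(iii) and \eqref{eq:H}, the residue of $g|_{Y^*}$ along $Q$ is therefore
\[
(\ell+1)\sum_{A\subset C}\phi_3(A,C)[P_A]=\sum_{A\subset C}\phi_3(A,C)[P_A]^0=u\sum_{A\subset C}\phi(A)[P_A]^0.
\]
On the other hand, the class of the cycle $[\phi]$ on $Y^*$ is $\sum\phi(A)[P_A]$. Using \eqref{eq:split}, form
\[
\xi_0=\bigl(\varepsilon(\ell+1)g,\ (\ell+1)u[\phi]\bigr)\in H^d_{Z-Z_0}(Y-Z_0,\sK).
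\]
In the exact sequence
\[
H^d_{Z_0}(Y,\sK)\to H^d_Z(Y,\sK)\to H^d_{Z-Z_0}(Y-Z_0,\sK)\to H^{d+1}_{Z_0}(Y,\sK),
\]
the class $\xi_0$ has trivial boundary, by Lemma~\ref{lem:local}(i). Choose a lift $\xi_1$ and put $\xi=(\ell^2\Fr_\lambda-1)\xi_1$. By Lemma~\ref{lem:local}(ii), $\xi$ does not depend on the lift. Hence it is Frobenius-invariant and a Hecke eigenclass, because $\xi_0$ is. We also write $\xi$ for its image in $H^d(Y,\sK)$.

\emph{Step 3: the pairing.} The residue of $\xi$ lies in $H^{2r}_Z(\cX,\sL_m(r))$, which by purity is the group of $\sL_m$-valued $r$-cycles on $Z$. By construction it is $(\ell^2-1)(\ell+1)u[\phi]$. The class $\iota^*\tau$ is defined on $\cX$, and residues commute with proper push-forward. Hence
\[
\int\iota^*\tau\cup\xi=\pm(\ell^2-1)(\ell+1)\,u\,\langle\iota^*\tau,[\phi]\rangle.
\]
Now apply \eqref{eq:period} and Lemma~\ref{lem:building}(iii).
\end{proof}

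\section{Selmer groups}

\subsection{Local conditions with torsion coefficients}

For a representation $W$ of $G_K$ over $E$, the Bloch--Kato Selmer group $\Sel(K,W)$ consists of the classes in $H^1(K,W)$ that lie in $H^1_f(K_v,W)$ at every finite place. That is, they are unramified at $v\nmid p$ and crystalline at $v\mid p$. For a lattice $T_W\subset W$, let $H^1_f(K_v,T_W)$ be the inverse image of $H^1_f(K_v,W)$.

In this section $W$ is unramified outside a finite set $S$ containing the places above $p$, is de Rham at $p$, and is pure of weight $0$ or $-1$ at every finite place. Then $W^\vee(1)$ has negative weight. By local duality, $H^1_f(K_v,W)$ equals $H^1(K_v,W)$ for $v\nmid p$, and equals $H^1_g(K_v,W)$ for $v\mid p$.

Fix an integer $h_0$ and, for each $v\mid p$, a finite extension $K_v^{\rm st}/K_v$. Call a finite $\cO[G_{K_v}]$-module \emph{semistable} if its restriction to $K_v^{\rm st}$ is a subquotient of a lattice in a semistable representation with Hodge--Tate weights in $[-h_0,h_0]$. Call a class in $H^1$ of such a module \emph{semistable} if the corresponding extension is. Semistable modules are closed under sums and subquotients, so the semistable classes form a submodule that is functorial in the coefficients. We take $h_0$ and $K_v^{\rm st}$ so large that all $T_W/p^m$ are semistable.

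\begin{lem}\label{lem:liu}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] Let $v\mid p$ and fix $m_0$. For all large $m$, the reduction modulo $p^{m_0}$ of any semistable class in $H^1(K_v,T_W/p^m)$ comes from $H^1_f(K_v,T_W)$.
\item[(ii)] Suppose $H^0(K,W)=\Sel(K,W)=0$. Then one power of $p$ kills, for every $i$, all the classes in $H^1(G_{K,S},T_W/\varpi^i)$ that are semistable above $p$.
\end{enumerate}
\end{lem}

\begin{proof}
A theorem of T.~Liu \cite{Liu} says that a lattice, all of whose reductions are semistable in the above sense, lies in a representation that is semistable over $K_v^{\rm st}$. So a class in $H^1(K_v,T_W)$ whose reductions are all semistable lies in $H^1_g=H^1_f$. Part (i) follows, because an inverse system of finite groups satisfies the Mittag-Leffler condition.

Suppose (ii) fails. Since $H^0(K,W/T_W)$ is finite, the classes in question generate an infinite submodule of the cofinitely generated module $H^1(G_{K,S},W/T_W)$. This submodule contains the image of $Ex$ for some non-torsion $x\in H^1(G_{K,S},T_W)$. Each reduction $x\bmod\varpi^i$ becomes semistable in $T_W/\varpi^j$ for some $j\geq i$. It is then itself semistable, as its extension module is a subquotient. Hence $x\in\Sel(K,W)$, a contradiction.
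\end{proof}

\section{Central \texorpdfstring{$L$}{L}-values and periods}

From now on $\Pi$ is as in the introduction, satisfies (irr), (prox) and (def), and has $L(\Pi,\frac12)\neq0$. We use the following standard fact. Let $\Gamma$ be a compact $p$-adic Lie group with reductive Lie algebra, and let $W$ be a semisimple representation with no invariants under the Lie algebra. Then $H^1(\Gamma,W)=0$.

\subsection{An auxiliary character for odd rank}

When $n$ is odd, we complete $\Pi$ to a representation of even rank.

\begin{prop}\label{prop:psi}
There is a Hecke character $\psi$ of $K$ with $\psi|_{\A_F^\times}=\eta$ such that:
\begin{enumerate}
\item[(i)] at each archimedean place, the exponent of $\psi$ exceeds those of $\Pi$ in absolute value;
\item[(ii)] $\psi$ is ramified at an inert prime where $\Pi$ is unramified;
\item[(iii)] $L(\psi,\frac12)\neq0$;
\item[(iv)] $\Sel(K,W)=0$, where $W=\Hom(V,V_\psi)$.
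\end{enumerate}
\end{prop}

\begin{proof}
At a non-split place, the Weil representation of $U(1)$ contains infinitely many characters. Prescribe eigenvectors at the archimedean places and at one inert prime, and choose the remaining Schwartz data so that the theta function is non-zero at the identity. Some automorphic character with the prescribed components then occurs in it. The Rallis inner product formula \cite{Yam} gives a $\psi$ satisfying (i)--(iii). Put $h=\dim\Sel(K,W)$ and suppose $h>0$. It suffices to lower $h$ while keeping (i)--(iii).

\emph{Step 1: twisting characters.} We have $W^\cc\simeq W^\vee$. By (i), the Hodge--Tate weights of $W$ at each embedding are non-zero and of one sign. So $W$, $W^\vee(1)$ and their conjugates are four non-isomorphic irreducible representations, and the Euler characteristic formula gives $\dim\Sel(K,W^\vee(1))=h$. Choose integral cocycles $x$ and $y$ representing non-zero Selmer classes of $W$ and $W^\vee(1)$. For this proof, let $S$ be a large finite set of primes, stable under $\cc$, such that $\cO_{K,S}$ is principal. The class $x\cup y\in H^2(G_{K,S},\cO(1))$ is locally trivial, hence trivial. Write $x\cup y=d\beta$.

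Let $K_\infty=K(\mu_{p^\infty},(\cO_{K,S}^\times)^{1/p^\infty})$. Its maximal subextension abelian over $K$ is finite over $K(\mu_{p^\infty})$. The characters $V_\psi$ and $\det W$ have non-parallel Hodge--Tate weights, so they have infinite order on $G_{K_\infty}$. The Lie algebra of the image of $G_{K_\infty}$ in $\GL(V\oplus V_\psi)$ is an ideal of a reductive Lie algebra. Using its centre, we find $g\in G_{K_\infty}$ that acts on each of $W$, $W^\cc$ and $V_\psi$ by a scalar different from $1$.

Choose primes $w=w_m$ of degree one whose Frobenius elements tend to $g$, with $w_m$ split in $K(\mu_{p^m},(\cO_{K,S}^\times)^{1/p^m})$. Class field theory gives a character $G_K\to\Z/p^m$ that is totally ramified at $w$, unramified elsewhere, and locally trivial at $S$. Subtracting its conjugate gives an anticyclotomic character $\nu_m$.

\emph{Step 2: a first-order obstruction.} Fix $k$ and let $m$ be large. Let $G_K$ act on $\cO_k[Z]/Z^2$ by $1+\nu_mZ$. Suppose that for some $a\in\cO$ the cocycle $ax$ lifts to a cocycle $ax+Zx_1$, unramified outside $S\cup\{w,\bar w\}$, such that $x_1$ comes from $H^1_f$ locally at $S$. Then $x_1\cup y-a\,\nu_m\cup\beta$ is a $2$-cocycle with values in $\cO_k(1)$. Its local invariants vanish away from $w$ and $\bar w$.

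After scaling $y$, the element $y_0=(g-1)^{-1}y(g)$ and its analogue for $\cc g\cc$ are integral. On the decomposition group at $w$, our $2$-cocycle is cohomologous to $-a\,\nu_m\cup(\beta+x\cup y_0)$, and the second factor is unramified. Put $\omega(g)=\beta(g)+\langle x(g),gy_0\rangle$. Summing the invariants at $w$ and $\bar w$ gives
\begin{equation}\label{eq:obs}
a\,\bigl(\omega(g)\pm\omega(\cc g\cc)\bigr)\equiv0\pmod{p^k},
\end{equation}
with a fixed sign.

We can arrange that the bracket is non-zero. Let $g_1,g_2$ act trivially on $V$, $V_\psi$ and $\mu_{p^\infty}$. Replacing $g$ by $g[g_1,g_2]$ preserves the properties required of $g$, and changes $\omega(g)$ by $\pm(\langle x(g_1),y(g_2)\rangle-\langle x(g_2),y(g_1)\rangle)$. The same holds for the conjugates. On the group of such $g_i$, the cocycles $x$, $y$ and their conjugates restrict to non-zero equivariant homomorphisms into non-isomorphic irreducible representations. Their joint values therefore span the direct sum, so the total change is non-zero for some $g_1,g_2$. We fix $g$ with non-zero bracket.

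\emph{Step 3: lowering the rank.} Twist $(W/T_W)\otimes\cO[\Z/p^m]$ by $\nu_m$. Consider the classes unramified outside $S\cup\{w,\bar w\}$ that lie in the image of $H^1_f(K_v,W)\otimes\cO[\Z/p^m]$ at each $v\in S$. Let $\mathfrak X_m$ be the Pontryagin dual of this group. It is a module over $\cO[[Z]]$, with $1+Z$ acting as the generator of $\Z/p^m$.

The character $\nu_m$ is trivial at $S$, and the global invariants and the local cohomology at $w,\bar w$ have bounded order. So the usual control argument applies with bounded errors. It shows that $\mathfrak X_m/Z$ is the sum of $\cO^h$ and a group of bounded order. With \eqref{eq:obs}, it also shows that for large $m$
\[
{\rm length}\;\mathfrak X_m/(p^k,Z^2)\leq(2h-1)\,{\rm length}\;\cO_k+O(1).
\]
The $\mathfrak X_m$ have a bounded number of generators. Along a subsequence they converge, modulo each power of the maximal ideal, to a finitely generated module $\mathfrak X_\infty$. Then $\mathfrak X_\infty/Z^2$ has $\cO$-rank less than $2h$, so $\mathfrak X_\infty$ has generic rank less than $h$. Its specialisation at $1+Z=\zeta$ thus has rank less than $h$ for almost all $\zeta\in\mu_{p^\infty}$. By considering Fitting ideals, we conclude that for almost all $\zeta$,
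\[
\dim\Sel(K,W\otimes\zeta^{\nu_m})<h\quad\text{for all large $m$ in the subsequence.}
\]

\emph{Step 4: keeping the $L$-value.} The Hilbert modular form induced from $\psi$ has trivial central character, and its central value over $K$ is $L(\psi,\frac12)^2\neq0$. By Waldspurger's theorem \cite{Wal}, it transfers to a form $f$ on a quaternion algebra containing $K$ with non-zero toric period. The algebra is totally definite, because the character of the torus is trivial. View $f$ as an integral $p$-adic form and project its values to the torus-invariant line.

Let $f_m$ be its translate by $\left(\begin{smallmatrix}1&1/Nw\\0&1\end{smallmatrix}\right)$ at the prime below $w$, in a basis that diagonalises the torus. Put $\Theta_m=\sum_zf_m(z)[\nu_m(z)]\in\cO[\Z/p^m]$, the sum running over the class group of the torus at the level of $f_m$. By the Hecke relation at $w$, the augmentation of $\Theta_m$ is $a_w-2$ times a fixed non-zero multiple of the period, where $a_w$ is the Hecke eigenvalue. Now $a_w-2$ tends to $V_\psi(g)+V_\psi(g)^{-1}-2\neq0$. So along a further subsequence, the $\Theta_m$ converge to a non-zero power series. For almost all $\zeta$ we get $\Theta_m(\zeta)\neq0$ for large $m$, and then $L(\psi\zeta^{\nu_m},\frac12)L(\psi\zeta^{-\nu_m},\frac12)\neq0$ by \cite{Wal}. A suitable $\psi\zeta^{\nu_m}$ therefore satisfies (i)--(iii) with a smaller $h$.
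\end{proof}

Put $\Sigma=\Pi$ if $n$ is even and $\Sigma=\Pi\boxplus\psi$ if $n$ is odd, and let $N=2r$ be its rank. In both cases $L(\Sigma,\frac12)\neq0$.

\begin{lem}\label{lem:def}
The representation $\Sigma$ is the base change of an automorphic representation $\sigma$ of $G=U(\WW)$, for some totally positive definite $\WW$.
\end{lem}

\begin{proof}
For even $n$ this is (def). For odd $n$ the global component group is $(\Z/2)^2$. It injects into the local component group at the prime $v_0$ of Proposition~\ref{prop:psi}(ii), because $\psi_{v_0}$ is ramified, while $\Pi_{v_0}$ contains the unramified quadratic character with odd multiplicity. Choose the members of the local packets on the positive definite spaces at infinity, and those with trivial character at the finite places $v\neq v_0$. At $v_0$, choose a member that makes the product character trivial. The local spaces then come from a global one, and \S\ref{ss:aut} applies.
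\end{proof}

\subsection{A non-zero period}

Let $G'=U(\WW\perp Ke)$. The next proposition follows the method of \cite{Peng}. We do not need to control the infinity type of $\Pi'$.

\begin{prop}\label{prop:seesaw}
For almost every prime $w_1$ of $K$ that is split over $F$, there is an automorphic representation $\sigma'$ of $G'$, with base change $\mathbf 1\boxplus\Pi'$ for a cuspidal $\Pi'$, such that:
\begin{enumerate}
\item[(i)] the period over $G$ is non-zero on $\sigma\otimes\sigma'$;
\item[(ii)] the Zariski closure of the image of $G_K$ on $V'=V_{\Pi'}$ contains $\SL_N$, and the image of inertia at $w_1$ contains a non-trivial unipotent element.
\end{enumerate}
\end{prop}

\begin{proof}
We use trivial splitting characters for spaces of even dimension. Since $L(\Sigma,\frac12)\neq0$, the root number is $+1$. By theta dichotomy \cite{HKS,GI,Paul}, there is a skew-hermitian space $\mathbb S$ of dimension $N$ to which all local theta lifts of $\sigma$ are non-zero. The global lifts to smaller spaces in its Witt tower vanish, because $\Sigma$ is tempered. So the global lift to $J=U(\mathbb S)$ is cuspidal, and it is non-zero by the Rallis inner product formula \cite{Yam}. Let $\pi$ be an irreducible summand of it, and let $\omega$ be the Weil representation of $J$ attached to $Ke$.

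Choose two more split primes $w_2,w_3$, so that $w_1,w_2,w_3$ lie over distinct primes of $F$ and all the data are unramified there. Each $\pi_{w_i}$ is generic and unitary, and $\omega_{w_i}$ is induced from a character of the mirabolic subgroup. By the Kirillov model, the unitary representation $\pi_{w_i}\otimes\omega_{w_i}$ is induced from a generic character of a maximal unipotent subgroup. So it weakly contains every tempered representation of $\GL_N$. Let $\rho_1$ be the Steinberg representation. Let $\rho_2$ be induced from unitary characters $(\mu,1,\dots,1)$, with $\mu$ of order greater than $2$ on the units. Let $\rho_3$ be a unitary supercuspidal representation.

Fix vectors in $\pi$ and $\omega$ away from the $w_i$. Multiplying forms by theta functions gives an equivariant map from $\bigotimes_i(\pi_{w_i}\otimes\omega_{w_i})$ to $L^2(J(F)\backslash J(\A_F))$. On the Bernstein component of $\rho_3$, its image is cuspidal. Translate the fixed vector of $\omega$ by the elements of a lattice in $\mathbb S_v$, at one further finite place $v$, using the Heisenberg group. As the lattice grows, it equidistributes in $\mathbb S\backslash\mathbb S(\A_F)$. The integral of $\theta_\varphi\bar\theta_{\varphi'}$ over this quotient is $\langle\varphi,\varphi'\rangle$. Since cusp forms decrease rapidly, dominated convergence shows that the averaged matrix coefficients of our products tend to those of $\bigotimes_i(\pi_{w_i}\otimes\omega_{w_i})$, up to a positive constant. Hence there are cuspidal representations $\pi'$ of $J$, not orthogonal to all the products of forms in $\pi$ with theta functions, such that $\pi'_{w_i}$ is arbitrarily close to $\rho_i$ for $i=1,2,3$.

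The theta kernel of $\WW\perp Ke$ restricts on $G$ to the product of those of $\WW$ and $Ke$. Exchanging the integrals over $G$ and $J$ shows that the lift of $\bar\pi'$ to $G'$ has an irreducible summand $\sigma'$ satisfying (i). By the unramified theta correspondence, its base change is $\mathbf 1\boxplus\Pi'$, where $\Pi'$ is the base change of $\pi'$ up to duality and a twist unramified at the $w_i$. By \cite{Min}, the same relation holds between the cuspidal supports at the $w_i$. The prime $w_3$ shows that $\Pi'$ is cuspidal. It is regular, because $G'$ is definite, and hence tempered. For $\pi'$ close enough, $\Pi'_{w_1}$ is therefore a twist of Steinberg.

So the image of inertia on $V'$ contains a regular unipotent element at $w_1$, and a pseudo-reflection of determinant $\neq\pm1$ at $w_2$. The first shows that the derived Lie algebra of the Zariski closure acts irreducibly. An irreducible semisimple Lie algebra that is normalised by such a pseudo-reflection is $\mathfrak{sl}_N$ \cite[Thm.~1.4]{Katz}.
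\end{proof}

\section{Arithmetic applications}

\subsection{The set-up}

Put $R=V_\Sigma$, which is $V$ or $V\oplus V_\psi$. Fix a lattice in each summand, and let $T\subset V$ be the one in $V$. Apply Proposition~\ref{prop:seesaw} with $w_1$ unramified in $K_1=K'(R,\mu_{p^\infty})$. This gives data (1)--(4) of \S\ref{s:con} with $\sP(\phi,\phi')\neq0$. Fix $\ell_0\notin S$ as in \S\ref{ss:sh}, and let $t$ and $t'$ be the resulting operators in ranks $N$ and $N+1$. Their eigenvalues on $\phi$ and $\phi'$ are non-zero. Enlarge $E$ so that it contains the eigenvalues of all elements of $G_K$ on $R$.

Suppose, for a contradiction, that $\Sel(K,V)\neq0$.

\begin{lem}\label{lem:gamma}
There are a cocycle $s:G_K\to T$ representing a Selmer class, an element $\gamma\in\cc\,G_{K'}$, an integer $k\geq1$, and $z\in\Z_p^\times$ of infinite order, with the following properties.
\begin{enumerate}
\item[(i)] $\epsilon(\gamma)=-z^k$. The eigenvalues of $\gamma^2$ on $V$ have the form $z^i$ with $0\leq i\leq2k$, and the eigenvalue $1$ is simple. For odd $n$, $\gamma^2$ acts on $V_\psi$ by $z^k$. Moreover $\gamma^2$ lies in the identity component of the Zariski closure of the image of $G_K$ on $R$.
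\item[(ii)] $\gamma^2$ does not have the eigenvalue $1$ on $V'$.
\item[(iii)] $s(\gamma^2)\notin(\gamma^2-1)V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\theta$ be the element in (prox), and let $k$ be its largest eigenvalue. Since $V^\cc\simeq V^\vee(1)$, the eigenvalues of $\theta$ are symmetric about $0$. The algebra $\mathfrak g$ is reductive and $\epsilon$ is non-zero on it, so it has a central element $\theta_0$ fixed by $\cc$ with $\epsilon(\theta_0)=2$. By (irr) and the same duality, $\theta_0$ acts on $V$ as the identity. For large $j$, choose $\gamma_\pm\in\cc\,G_{K'}$ lifting $\cc\exp(p^j(k\theta_0\mp\theta))$. Both satisfy (i) with $z=\exp(2p^j)$. For the assertion on $V_\psi$, note that its composite with the transfer is $\eta\epsilon$.

We claim that ${\rm Ind}_K^FV$ has an irreducible summand $V_0$, with non-zero Selmer group over $F$, on which one of $\gamma_\pm$ has the eigenvalue $1$. This is clear if the induction is irreducible. Otherwise it is $V_0\oplus V_0\eta$, and there are two cases. If $V_0^\vee(1)\simeq V_0$, the two lines on which $\theta=\pm k$ are paired with each other. So $\cc$ acts on them by opposite signs, and each summand has the eigenvalue $1$ for one of $\gamma_\pm$. If $V_0^\vee(1)\simeq V_0\eta$, then $n$ is even and $V_0$ is attached to a regular algebraic descent of $\Pi$ to $F$. Complex conjugations have trace zero on it by \cite{CLH}. The Euler characteristic formula then shows that both summands have Selmer groups of the same dimension. This proves the claim; let $\gamma$ be the element it provides.

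We may multiply $\gamma$ on the left by $g\in G_{K_1}$ without affecting any of this. The image of $G_{K_1}$ on $V'$ is normal in that of $G_K$ and contains a non-trivial unipotent element, so its Zariski closure contains $\SL_N$. Conjugation by $\gamma$ acts on matrices by $g\mapsto M\,{}^tg^{-1}M^{-1}$ for some $M$. By Schur's lemma, $(g\gamma)^2$ then acts on $V'$ as a fixed scalar times $(gM)\,{}^t(gM)^{-1}$. Since $N$ is even, this has no eigenvalue $1$ when $gM$ is a generic antidiagonal matrix of determinant $\det M$. So we can achieve (ii).

Finally, a non-zero Selmer class of $V_0$ restricts to a homomorphism on $G_{K_1(V')}$ whose image spans $V_0$. Multiplying $\gamma$ by an element of this group, we can make the value of the class at $\gamma$ lie outside $(\gamma-1)V_0$. Shapiro's lemma gives (iii).
\end{proof}

For each large $m$, the Chebotarev theorem gives a prime $\lambda=\lambda_m$ of $F$ of degree one, not above $S$, whose Frobenius is as close to $\gamma$ as we like on $K'$, $R$, $V'$, $\mu_{p^\infty}$ and $s$. We take it congruent to $\gamma$ modulo $p^m$ at least. The Satake parameters $\alpha_i^{\pm1}$ are $\ell$ times the eigenvalues on $R$ of $\Fr_\lambda\in G_K$, which is close to $\gamma^2$. So we can also ensure (5) and (6) of \S\ref{s:con}.

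From now on, \emph{bounded} means bounded independently of $m$. By Lemma~\ref{lem:gamma}(i),(ii), the right-hand side in Theorem~\ref{thm:rec} has bounded valuation.

\subsection{The Galois cohomology classes and their local conditions}

\begin{lem}\label{lem:tate}
The class $\tau\in H^N(\bar X',\sL'(r))$ is $G_K$-invariant modulo torsion.
\end{lem}

\begin{proof}
Rationally, $\tau$ lies in a sum of modules $M=H(\pi'_f)$, where $\pi'$ has base change $\mathbf 1\boxplus\Pi'$. By \eqref{eq:dim}, $\dim M\leq N$. By Theorem~\ref{thm:ES}, every $g$ in the Zariski closure of $G_K$ in $\GL(V'\oplus M)$ satisfies $(g-1)P_g(g)=0$ on $M$, where $P_g$ is its characteristic polynomial on $V'$. In particular the kernel of the action on $V'$ is unipotent. So the semisimplification of $M$ is a representation of the closure of $G_K$ in $\GL(V')$. Its restriction to $\SL_N$ has weights among those of $\mathbf 1\oplus V'$, so it is standard or trivial.

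If it is standard, $g-1$ is invertible on $M$ for $g$ in a dense set. Then $P_g(g)=0$ for all $g$, so $\Fr_\lambda$ has no fixed vector in $M$, and the component of $\tau$ in $M$ is zero. If it is trivial, the eigenvalues of $g$ on $M$ are constant on the cosets of $\SL_N$, so they all equal $1$. Then $P_g(g)$ is invertible for $g$ in a dense set, and $G_K$ acts trivially on $M$.
\end{proof}

Put $H=H^d(\bar X,\sL^\vee(r))$, and let $H_0$ be its image in $H[1/p]/\ker t$. By Lemma~\ref{lem:t}, $t^2$ kills the kernel of $H\to H_0$. Hence cup product with $t^2\xi$ defines an element
\[
\xi_m\in\Hom(H_0,\cO_m(1)),
\]
which is fixed by the decomposition group at $\lambda$.

\begin{prop}\label{prop:kappa}
There is a class $\kappa\in H^1(K,H_0)$ with the following properties.
\begin{enumerate}
\item[(i)] $H_0$ and $\kappa$ are unramified outside $S\cup\{\lambda\}$.
\item[(ii)] The element $\xi_m(\kappa|_{I_\lambda})\in H^1(I_\lambda,\cO_m(1))=\cO_m$ has bounded valuation.
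\item[(iii)] There are $h_0$ and $K_v^{\rm st}$, independent of $m$, such that the extension of $E$ by $H_0[1/p]$ defined by $\kappa$ is semistable over $K_v^{\rm st}$, with Hodge--Tate weights in $[-h_0,h_0]$, for all $v\mid p$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:t} and~\ref{lem:tate}, $t'\tau$ is $G_K$-invariant. The operator $t'$ also kills the targets of all the Hochschild--Serre differentials leaving it. So $t'^{N+1}\tau$ lifts to a class $\tilde\tau$ in the continuous cohomology $H^N(X',\sL'(r))$. Using the map $\iota^*\sL'\to\sL^\vee$, form $t\,\iota^*t'\tilde\tau\in H^N(X,\sL^\vee(r))$. It is geometrically trivial by Lemma~\ref{lem:t}, so it defines a class in $H^1(K,H)$. Let $\kappa$ be the image of this class in $H^1(K,H_0)$.

Let $v$ be a prime not above $S$. Over $K_v^{\rm ur}$, two lifts of a geometric class differ by an element of $H^1(I_v,H^{N-1}(\bar X',\sL'(r)))$, which is killed by $t'$. So $t'\tilde\tau$ agrees there with the extension of $t'^{N+2}\tau$ to the smooth model of $X'$. If $v\neq\lambda$, then $X$ too has a smooth model, and (i) follows. If $v=\lambda$, the element in (ii) is $\int\iota^*\tau\cup\xi$ times fixed powers of the eigenvalues of $t$ and $t'$, up to sign. So (ii) follows from Theorem~\ref{thm:rec}.

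Over $K'$, the map $t\,\iota^*t'$ is induced by an algebraic correspondence between smooth projective varieties (\S\ref{ss:sh}). By Lemma~\ref{lem:t}, it is zero on geometric cohomology in every degree. Rationally, $\kappa$ is the value of its Abel--Jacobi class on the invariant vector $t'^{N+1}\tau$. Abel--Jacobi classes lie in $H^1_g$ \cite[Thm.~B]{NN}. So the extension in (iii) is de Rham, with weights bounded in terms of $N$ and $L$.

A de Rham representation is semistable if its Jordan--H\"older factors are, so it remains to treat the semisimplification of each $H(\pi_f)$ with $\pi$ of tempered type. As in Lemma~\ref{lem:tate}, Theorem~\ref{thm:ES} shows that it is an algebraic representation of the Zariski closure of $G_K$ in $\GL(V_\pi)$. So it is semistable over any field over which $V_\pi$ is. The group at $p$ and its level $U_p$ do not depend on $m$, so $\pi_p$ lies in a fixed finite set of Bernstein components. The restriction of the local parameter to inertia is constant on each of these \cite{Moe}. Local-global compatibility (\S\ref{ss:aut}) now gives the fields $K_v^{\rm st}$.
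\end{proof}

\subsection{Applying the congruence relation}

Let $M_m\subset\Hom(H_0,\cO_m(1))$ be the submodule on which the Hecke operators away from $S\cup\{\ell\}$ act as they do on $\phi$. It contains $\xi_m$. It is a submodule of the reduction of a lattice in $t\,H^d(\bar X,\sL(r))[1/p]$, so it has two properties.
\begin{itemize}
\item[(P1)] Every $g\in G_K$ is killed on $M_m$ by its characteristic polynomial on $R$. This follows from Theorem~\ref{thm:ES} and the Chebotarev theorem.
\item[(P2)] The image of $\cO[G_K]$ in ${\rm End}(M_m)$ satisfies the standard polynomial identity of degree $2N$. This follows from \eqref{eq:dim} and the Amitsur--Levitzki theorem.
\end{itemize}

\begin{prop}\label{prop:isotypic}
There are $G_K$-equivariant maps $j_m:T\to M_m$ and an integer $c$, independent of $m$, such that $p^c\xi_m\in j_m(T)$.
\end{prop}

\begin{proof}
We write the proof for odd $n$, and write $\psi$ also for the character $V_\psi$. For even $n$, omit every term involving $\psi$; Step~3 is then not needed.

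Let $\Gamma$ be the group of sequences $(g_m)$ in $G_K$ for which there is a $g\in\GL(R)$ with $g_m\equiv g\pmod{p^m}$ on the lattice in $R$, for all $m$. It acts on $R$ and on $M=(\prod M_m)[1/p]$, and (P1) and (P2) hold for this action. The element $\mathbf F=(\Fr_{\lambda_m})$ acts on $R$ as $\gamma^2$ and fixes $\boldsymbol\xi=(\xi_m)$. We have $\boldsymbol\xi\neq0$ by Proposition~\ref{prop:kappa}(ii). Fix a finite subset $\Omega\subset G_K$ that topologically generates the image of $G_K$ in $\GL(R)$, and view its elements as constant sequences.

\emph{Step 1: the structure in characteristic zero.} Let $\Gamma_0\subset\Gamma$ be any finitely generated subgroup containing $\Omega$ and $\mathbf F$. We claim that $M'=E[\Gamma_0]\boldsymbol\xi$ is an extension of $V$ by a module on which $\Gamma_0$ acts through $\psi$.

By Shirshov's theorem, a finitely generated algebra with a polynomial identity, in which all words in the generators are algebraic, is finite-dimensional. So $M'$ is finite-dimensional. Extend scalars to $\overline{\Q}_p$, and let $\mathbf G$ be the Zariski closure of $\Gamma_0$ in $\GL(R\oplus M')$. It satisfies (P1). Hence the kernel $\mathbf U$ of its action on $R$ is unipotent, and $\mathbf G=\mathbf L\ltimes\mathbf U$ with $\mathbf L$ reductive. By Lemma~\ref{lem:gamma}(i), we may choose $\mathbf L$ and a maximal torus $\mathbf T\subset\mathbf L$ that contains the semisimple part of $\mathbf F$.

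The weights of $\mathbf T$ on $R$ are distinct, by Sen's theorem, because the Hodge--Tate weights are. By (P1) they include all the weights of $M'$. The connected centre of $\mathbf L^\circ$ acts on $V$ and $V_\psi$ by different characters, since $\det W$ has infinite order. This gives an $\mathbf L$-stable decomposition $M'=M'_V\oplus M'_\psi$.

Suppose $u\in\mathbf U$ commutes with $\mathbf T$. For generic $x\in\mathbf T$, the element $xu$ is killed by a separable polynomial, so $u=1$. Thus ${\rm Lie}\,\mathbf U$ has no zero weight, and therefore no weight in the root lattice. By (irr), any two weights of $V$ differ by an element of the root lattice. It follows that ${\rm Lie}\,\mathbf U=\mathfrak u^+\oplus\mathfrak u^-$, where $\mathfrak u^+\subset\Hom(M'_V,M'_\psi)$ and $\mathfrak u^-\subset\Hom(M'_\psi,M'_V)$. Then $[\mathfrak u^-,\mathfrak u^+]=0$, and so $\mathfrak u^-\mathfrak u^+=0$.

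By Lemma~\ref{lem:gamma}(i), $\boldsymbol\xi$ is a weight vector, and its weight $\mu$ is the weight of $V$ on which $\gamma^2$ is trivial. The exponent $i$ in that lemma extends to a linear form on the span of the weights of $V$, and $\mu$ is the only weight at which it is minimal. So $\mu$ is the highest weight of $V$ for some Borel subgroup $\mathbf B\supset\mathbf T$, and $\boldsymbol\xi$ is a highest weight vector. It thus lies in the $V$-isotypic part of $M'$ for $\mathbf L^\circ$. This part is $V\otimes D$, with $D$ a representation of $\mathbf L/\mathbf L^\circ$.

Each component of $\mathbf L$ contains an element $g$ that normalises $(\mathbf B,\mathbf T)$. It commutes with the sum $2\rho^\vee$ of the positive coroots. Apply (P1) to $g\cdot2\rho^\vee(x)\cdot y$, with $y$ in the connected centre, and compare the eigenvalues of top degree in $x$ on which $y$ acts as it does on $V$. On $R$ there is only one such eigenvalue. So all the eigenvalues of $g$ on $D$ are $1$, and $D$ is trivial. Varying $y$ alone shows in the same way that $\mathbf L$ acts on $M'_\psi$ through $\psi$. Hence $\mathbf L\boldsymbol\xi$ spans a copy $V_1$ of $V$, we have $M'=V_1+\mathfrak u^+V_1$, and $\mathbf G$ acts on $\mathfrak u^+V_1$ through $\psi$. This proves the claim.

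\emph{Step 2: uniformity.} For the smallest $\Gamma_0$, choose an $E$-linear section $j:V\to M'$ whose image contains $\boldsymbol\xi$. By Step~1 for larger $\Gamma_0$ and Schur's lemma,
\begin{equation}\label{eq:j}
(g'-\psi(g'))(gj-jg)=0\qquad\text{for all }g,g'\in\Gamma.
\end{equation}
After scaling, $j$ is given by linear maps $j_m:T\to M_m$. Let $\Omega_m$ be the union of $\Omega$ and the kernel of the action of $G_K$ on the lattice in $R$ modulo $p^m$. This set generates $G_K$. For any sequences $g_m,g'_m\in\Omega_m$, the set of indices splits into finitely many parts, on each of which both sequences agree with elements of $\Gamma$. So one power of $p$ kills the left-hand side of \eqref{eq:j}, with $j_m$ in place of $j$, for all $m$ and all $g,g'\in\Omega_m$. After scaling again, each $j_m$ is therefore $G_K$-equivariant modulo the submodule $M_m^\psi$ on which $G_K$ acts through $\psi$. Its image contains $p^c\xi_m$ for some fixed $c$.

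\emph{Step 3: splitting the extension.} The cocycle $g\mapsto gj_mg^{-1}-j_m$ takes values in $\Hom(T,M_m^\psi)$, which is a direct sum of modules $T_W/\varpi^i$. It is unramified outside $S\cup\{\lambda\}$. The corresponding extension of $T/p^m$ is a submodule of $M_m\oplus T/p^m$. So by Proposition~\ref{prop:kappa}(iii), its components are semistable above $p$, after a fixed enlargement of $h_0$ and $K_v^{\rm st}$.

The eigenvalues of $\gamma^2$ on $W$ are $z^i$ with $|i|\leq k$, whereas $\epsilon(\gamma^2)=z^{2k}$. So a bounded power of $p$ kills the ramification of the cocycle at $\lambda$. By Proposition~\ref{prop:psi}(iv) and Lemma~\ref{lem:liu}(ii), a bounded power of $p$ kills its class. After scaling, we can thus make $j_m$ equivariant by adding a map into $M_m^\psi$. Then $p^c\xi_m\in j_m(T)+M_m^\psi$ for a larger fixed $c$. Apply $\Fr_\lambda-\psi(\Fr_\lambda)$. It kills $M_m^\psi$ and multiplies $\xi_m$ by $1-z^k\neq0$, which finishes the proof.
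\end{proof}

\subsection{On the Bloch--Kato conjecture in rank \texorpdfstring{$0$}{0}}

\begin{thm}\label{thm:BK}
Let $\Pi$ be as in the introduction, and assume {\rm (irr)}, {\rm (prox)} and {\rm (def)}. If $L(\Pi,\frac12)\neq0$, then $\Sel(K,V_\Pi)=0$.
\end{thm}

\begin{proof}
Suppose not, and keep the notation above. By purity, $H^1(K_v,V)=0$ for $v\nmid p$. After scaling $s$ at the outset, we may therefore assume that it is locally trivial at the primes above $S$ that do not divide $p$. It is unramified outside $S$.

The transpose of $j_m$ is an equivariant map $H_0\to T^\vee(1)/p^m$. Let $\kappa_m\in H^1(K,T^\vee(1)/p^m)$ be the image of $\kappa$. Its restriction to $I_\lambda$ is a linear form
\[
\partial\kappa_m:T/(\gamma^2-1)T\to\cO_m,
\]
and the local Tate pairing of $\kappa_m$ and $s$ at $\lambda$ is $\pm\partial\kappa_m(s(\gamma^2))$. By Propositions~\ref{prop:kappa}(ii) and~\ref{prop:isotypic}, $\partial\kappa_m$ takes a value of bounded valuation. Its source is a fixed module of rank one, in which $s(\gamma^2)$ is not torsion. So the local pairing at $\lambda$ has valuation less than some $m_0$ that does not depend on $m$.

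Take $m$ large and reduce modulo $p^{m_0}$. At $v\mid p$, the class $\kappa_m$ is semistable by Proposition~\ref{prop:kappa}(iii). By Lemma~\ref{lem:liu}(i), its reduction comes from $H^1_f(K_v,T^\vee(1))$, and so is orthogonal to $s$. At the other primes above $S$, the class $s$ is trivial. At all remaining primes $v\neq\lambda$, both classes are unramified. Thus exactly one local pairing is non-zero modulo $p^{m_0}$, which contradicts global reciprocity.
\end{proof}

\subsection{On symmetric powers}

\begin{thm}\label{thm:sym}
Let $f$, $n$, $\chi$ and $\Pi=(\Sym^{n-1}f)_K\otimes\chi$ be as in Theorem~\ref{C}. If $L(\Pi,\frac12)\neq0$, then $\Sel(K,V_\Pi)=0$.
\end{thm}

\begin{proof}
Let $E_0$ be the completion of the Hecke field of $f$. Under either assumption on $f$, the image of its Galois representation $\rho_f:G_F\to\GL_2(E_0)$ contains an open subgroup of $\SL_2(E_0)$ \cite[App.~B]{Ne1}. This gives (irr), and identifies $[\mathfrak g,\mathfrak g]$ with $\mathfrak{sl}_2(E_0)$. Since $\rho_f$ is odd, the matrix $\rho_f(\cc)$ lies in $\mathfrak{sl}_2(E_0)$. As an element of the Lie algebra it is fixed by $\cc$, and its eigenvalues on $V$ are $n-1,n-3,\dots,1-n$. This gives (prox).

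The symmetric power is automorphic by Newton--Thorne \cite{NT}, and it remains cuspidal over $K$ by (irr). The condition on $\chi$ makes $\Pi$ conjugate self-dual, with distinct exponents in $\frac12+\Z$.

It remains to check (def) for even $n$. If $4\mid n[F:\Q]$, there is a totally definite hermitian space whose unitary group is quasi-split at all finite places. Otherwise there is one that is quasi-split away from the given non-split prime. At that prime $\Pi$ is a twist of Steinberg, so its packet is non-empty on both local forms. In both cases $\Pi$ descends by \S\ref{ss:aut}, and Theorem~\ref{thm:BK} applies.
\end{proof}

\begin{thebibliography}{LTXZZ}
\small
\bibitem[ACR]{ACR} R.~Alonso, F.~Castella, \'O.~Rivero, \emph{The diagonal cycle Euler system for $\GL_2\times\GL_2$}, arXiv:2106.05322.
\bibitem[BD]{BD} M.~Bertolini, H.~Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).
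\bibitem[BK]{BK} S.~Bloch, K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, 1990.
\bibitem[Boy]{Boyer} P.~Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).
\bibitem[BS]{BS} M.~Burger, P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).
\bibitem[BSV]{BSV} A.~Burungale, M.~Sangiovanni Vincentelli, \emph{Theta classes on modular curves and Euler systems II}, arXiv:2612.04472.
\bibitem[Car]{Car} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[CLH]{CLH} A.~Caraiani, B.~V.~Le Hung, \emph{On the image of complex conjugation in certain Galois representations}, Compos. Math. 152 (2016).
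\bibitem[CD]{CD} F.~Castella, K.~T.~Do, \emph{Diagonal cycles and anticyclotomic Iwasawa theory of modular forms}, arXiv:2303.06751.
\bibitem[CH]{CH} F.~Castella, M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. 370 (2018).
\bibitem[CZ]{CZ} R.~Chen, J.~Zou, \emph{Arthur's multiplicity formula for even orthogonal groups and unitary groups}, arXiv:2103.07956.
\bibitem[ChH]{ChH} G.~Chenevier, M.~Harris, \emph{Construction of automorphic Galois representations II}, Camb. J. Math. 1 (2013).
\bibitem[Cor]{CZa} M.~Corato-Zanarella, \emph{First explicit reciprocity law for unitary Friedberg--Jacquet periods}, arXiv:2602.09831.
\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[Do]{Do} K.~T.~Do, \emph{Anticyclotomic Euler system over biquadratic fields}, arXiv:2409.19819.
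\bibitem[GI]{GI} W.~T.~Gan, A.~Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).
\bibitem[HKS]{HKS} M.~Harris, S.~Kudla, W.~Sweet, \emph{Theta dichotomy for unitary groups}, J. Amer. Math. Soc. 9 (1996).
\bibitem[HT]{HT} M.~Harris, R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.
\bibitem[KMSW]{KMSW} T.~Kaletha, A.~M\'inguez, S.~W.~Shin, P.-J.~White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
\bibitem[Kat]{Katz} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, 1990.
\bibitem[KR1]{KR1} S.~Kudla, M.~Rapoport, \emph{Special cycles on unitary Shimura varieties I}, Invent. Math. 184 (2011).
\bibitem[KR2]{KR2} S.~Kudla, M.~Rapoport, \emph{Special cycles on unitary Shimura varieties II}, J. Reine Angew. Math. 697 (2014).
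\bibitem[LRZ]{LRZ} C.~Li, M.~Rapoport, W.~Zhang, \emph{Quasi-canonical AFL and arithmetic transfer conjectures at parahoric levels}, arXiv:2404.02214.
\bibitem[LZ]{LZ} C.~Li, W.~Zhang, \emph{Kudla--Rapoport cycles and derivatives of local densities}, J. Amer. Math. Soc. 35 (2022).
\bibitem[Liu]{Liu} T.~Liu, \emph{Torsion $p$-adic Galois representations and a conjecture of Fontaine}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem[LTXZZ]{LTXZZ} Y.~Liu, Y.~Tian, L.~Xiao, W.~Zhang, X.~Zhu, \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives}, Invent. Math. 228 (2022).
\bibitem[MR]{MR} B.~Mazur, K.~Rubin, \emph{Diophantine stability}, Amer. J. Math. 140 (2018).
\bibitem[Min]{Min} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem[Moe]{Moe} C.~M\oe glin, \emph{Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques}, Pacific J. Math. 233 (2007).
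\bibitem[Mok]{Mok} C.~P.~Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Ne1]{Ne1} J.~Nekov\'a\v{r}, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).
\bibitem[Ne2]{Ne2} J.~Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[NN]{NN} J.~Nekov\'a\v{r}, W.~Nizio\l, \emph{Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields}, Algebra Number Theory 10 (2016).
\bibitem[NT]{NT} J.~Newton, J.~Thorne, \emph{Symmetric power functoriality for Hilbert modular forms}, arXiv:2212.03595.
\bibitem[Pau]{Paul} A.~Paul, \emph{Howe correspondence for real unitary groups}, J. Funct. Anal. 159 (1998).
\bibitem[Pen]{Peng} H.~Peng, \emph{On the Beilinson--Bloch--Kato conjecture for polarized motives}, arXiv:2509.18615.
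\bibitem[RSZ]{RSZ} M.~Rapoport, B.~Smithling, W.~Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).
\bibitem[Tao]{Tao} Z.~Tao, \emph{Arithmetic level raising theorem for some unitary Shimura varieties mod $p$}, arXiv:2412.03519.
\bibitem[Tat]{Tate} J.~Tate, \emph{Algebraic cycles and poles of zeta functions}, Arithmetical Algebraic Geometry, Harper \& Row, 1965.
\bibitem[VW]{VW} I.~Vollaard, T.~Wedhorn, \emph{The supersingular locus of the Shimura variety of ${\rm GU}(1,n-1)$ II}, Invent. Math. 184 (2011).
\bibitem[Wal]{Wal} J.-L.~Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compos. Math. 54 (1985).
\bibitem[XZ]{XZ} L.~Xiao, X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem[Yam]{Yam} S.~Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).
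\bibitem[Zho]{Zhou} R.~Zhou, \emph{Motivic cohomology of quaternionic Shimura varieties and level raising}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\end{thebibliography}

\end{document}
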